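\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem*{theo*}{Theorem}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\oo}{\mathbf{o}}
\newcommand{\rev}{\overleftarrow{\xi}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title{The critical contact process seen from its extinction time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how the critical contact process on $\Z^d$ dies out. In every
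dimension, the process read backwards from its extinction time and centred
at the last infected site converges in total variation as the initial set
grows, whatever the shape of this set. We deduce that the process modulo
translations has a unique stationary measure. Under mean-field bounds, we
then prove a local limit theorem for its transition probabilities and
describe both ends of the process conditioned to die at a given remote time.
The examples are the nearest-neighbour process in all dimensions and the
spread-out process above dimension four.
\end{abstract}

\maketitle

\section{Introduction}

The last generations of a critical Galton--Watson process are well
understood. Killed at extinction, the process has a unique stationary
measure $\pi$ up to a constant, see Kesten, Ney and Spitzer \cite{KNS66} and
Karlin and McGregor \cite{KM67}. When the variance is finite, the probability
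to go from $i$ to $j$ individuals in $n$ generations is equivalent to a
constant times $i\,\pi(j)\,n^{-2}$, see \cite{KNS66}. The measure $\pi$ also
governs the process read backwards from extinction, which was introduced by
Esty \cite{Es75}; see D\'avila Felipe and Lambert \cite{DL18} for
non-Markovian branching processes. Without criticality, uniqueness may fail,
see Kingman \cite{Ki65}. These results rest on the independence of distinct
families.

In the contact process, families overlap and a state is a set rather than a
number. The natural counterpart of the Galton--Watson chain is then the
process modulo translations. Its subcritical phase is well understood. After
the work of Ferrari, Kesten and Mart\'inez \cite{FKM96} in discrete time, the
Yaglom limit was obtained by Sturm and Swart \cite{SS14} and by Andjel,
Ezanno, Groisman and Rolla \cite{AEGR15}. Arrejor\'ia, Groisman and Rolla
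\cite{AGR20} then proved that the quasi-stationary distribution is unique.
As pointed out in \cite{SS14}, the techniques used there do not apply at the
critical point.

The critical process dies out, by the theorem of Bezuidenhout and Grimmett
\cite{BG90}. In dimension one, Cox, Durrett and Schinazi \cite{CDS91}
described the process started from a half-line and seen from its edge. For
the spread-out process above dimension four, van der Hofstad and Holmes
\cite{HH13} proved that the probability to survive up to time $t$ is
equivalent to a constant times $t^{-1}$. For spread-out oriented percolation
in these dimensions, van der Hofstad, den Hollander and Slade constructed the
process conditioned on non-extinction \cite{HHS02}. They also proved, by a
lace expansion, that the probability to die exactly at time $n$ is equivalent
to a constant times $n^{-2}$ \cite{HHS07a,HHS07b}. To our knowledge, the
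uniqueness of the stationary measure and the existence of a limit seen from
the extinction time have remained open for the critical contact process in
every dimension. The same is true of the asymptotics of the density of the
extinction time.

We settle the first two questions in all dimensions, and the third one for
the spread-out process above dimension four.

\medskip

Let $\xi=(\xi_t,t\geq0)$ be the contact process, started under $\P_A$ from a
finite non-empty set $A\subset\Z^d$, and let $\tau$ be its extinction time.
Just before $\tau$ there is a single infected site $x_*$. We set:
\[
\rev_s=\xi_{(\tau-s)-}-x_*\quad\text{for } 0\leq s<\tau,
\qquad \rev_s=\emptyset\quad\text{for } s\geq\tau .
\]
Let $S$ be the set of finite non-empty subsets of $\Z^d$ modulo translations,
$[A]$ the class of $A$, and $\oo$ the class of singletons. For $B\in S$, put
$P_t(A,B)=\P_A([\xi_t]=B)$. A \emph{stationary measure} is a function
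$\mu:S\to[0,\infty)$ such that $\mu P_t=\mu$ for all $t\geq0$. Our main result
gathers Theorems \ref{theo:top} and \ref{theo:unique}, Corollary
\ref{cor:late} and Lemma \ref{lem:nn}.

\begin{theo*}[The process seen from the extinction time]
Consider the critical nearest-neighbour contact process on $\Z^d$, with
$d\geq1$.
\begin{itemize}
\item[(i)] There is a probability measure $\Q$ such that, for every $K>0$, the
law of $\rev$ under $\P_A$ converges to $\Q$ in total variation on $[0,K]$
as $|A|\to\infty$, uniformly in the shape of $A$. The same limit is obtained
under $\P_A(\,\cdot\mid\tau>t)$ when $A$ is fixed and $t\to\infty$.
\item[(ii)] There is a unique stationary measure $\pi$ with $\pi(\oo)=1$.
It is given by:
\[
\pi(B)=\lim_{|A|\to\infty}\int_0^\infty P_t(A,B)\,dt .
\]
\item[(iii)] Modulo translations, $\Q$ is the law of the Markov chain started
at $\oo$ with transition probabilities
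$\hat P_t(B,C)=\pi(C)P_t(C,B)/\pi(B)$.
\end{itemize}
\end{theo*}

The proof needs no scaling limit and no estimate on critical exponents. It
only uses that $\tau$ is finite and has an infinite mean. We pick infected
sites at the times of a Poisson process of low intensity and follow their
descendants. With probability bounded from below by an absolute constant, one
of these families outlives the rest of the infection and has a law which does
not depend on $A$, see Proposition \ref{prop:minor}. As $\tau$ has an
infinite mean, this family can be made arbitrarily long-lived. Doeblin's
contraction argument then shows that $A$ is forgotten.

\medskip

Above the upper critical dimension we can condition on the exact value of
$\tau$. The function $h$ below is the harmonic function of Lemma
\ref{lem:restart}, and $h(\{0\})=1$. See Theorem \ref{theo:llt}, Corollary
\ref{cor:exact} and Lemma \ref{lem:spread} for precise statements.

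\begin{theo*}[Local limit theorem]
Consider the critical, sufficiently spread-out, contact process on $\Z^d$,
with $d>4$. Set $c=\lim_{t\to\infty}t\,\P_{\{0\}}(\tau>t)$. For all $A$ and
$B$, we have:
\[
\lim_{t\to\infty}t^2P_t(A,B)=c\,h(A)\,\pi(B).
\]
In particular, the density of $\tau$ under $\P_A$ is equivalent to
$c\,h(A)\,t^{-2}$. Conditionally on $\{\tau=t\}$, the beginning of $\xi$ and
the beginning of $\rev$ are asymptotically independent. They converge
respectively to the $h$-transform of $\P_A$ and to $\Q$.
\end{theo*}

\begin{rem}
The second Theorem is the analogue of the local theorem of \cite{KNS66}. We
deduce it from the first Theorem and from the estimates of \cite{HS04,HH13},
with no further expansion. In contrast with \cite{HHS07a}, we get no error
term. For $d\leq4$, we only obtain a version integrated in time, see
\eqref{eq:integrated}.
\end{rem}

\textbf{Outline.} Section \ref{sec:not} recalls the graphical representation
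and two of its consequences. In Section \ref{sec:memory}, we construct the
last surviving family and prove the loss of memory. Section \ref{sec:top}
gives the limit of the reversed process and the uniqueness of $\pi$. Section
\ref{sec:appli} deals with the process conditioned to die after, and then at,
a remote time. These results are stated under assumptions $(H1)$--$(H4)$,
which we check on two examples in Section \ref{sec:ex}.

\section{Notations and definitions}
\label{sec:not}

We refer to Liggett \cite{Li99} for background on the contact process.

\begin{itemize}
\item $D$ is a symmetric probability measure on $\Z^d\setminus\{0\}$ with
finite support, which charges the unit vectors, and $\lambda>0$.
\item The graphical representation consists of independent Poisson processes:
recovery marks at rate $1$ on each site, and arrows from $x$ to $y$ at rate
$\lambda D(y-x)$. Its filtration is $(\F_t,t\geq0)$. A path moves forward in
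time, may jump along arrows and avoids the recovery marks.
\item $\xi^{A,s}_t$ is the set of sites reached at time $s+t$ by a path
starting in $A$ at time $s$, and $\xi^A=\xi^{A,0}$. Under $\P_A$, $\xi$ stands
for $\xi^A$. We write $\P_0$ for $\P_{\{0\}}$. Initial sets are always finite.
\item $\tau(\zeta)$ is the extinction time of a trajectory $\zeta$, and
$\tau=\tau(\xi)$. We set $\theta_A(t)=\P_A(\tau>t)$ and
$q(A,t)=1-\theta_A(t)$, as well as $\theta=\theta_{\{0\}}$ and
\[
\Theta(T)=\int_0^T\theta(t)\,dt=\E_0[\tau\wedge T].
\]
\item A translation invariant function of $A$ is identified with a function
on $S$. For two probability measures, $\|\nu-\nu'\|=\sup_E|\nu(E)-\nu'(E)|$.
\end{itemize}

The chain $[\xi]$ is irreducible on $S$, so $P_t(B,C)>0$ for all $t>0$ and
$B,C\in S$. It jumps to $\emptyset$ only from $\oo$, at rate $1$. Hence the
density of $\tau$ under $\P_A$ is:
\[
f_A(t)=P_t(A,\oo).
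\]
The graphical representation satisfies the Harris--FKG and BK inequalities,
see \cite{BG91,Li99}. We have:
\begin{equation}
\label{eq:basic}
\theta_A(t)\leq|A|\,\theta(t)\quad\text{and}\quad
(1-\theta(t))^{|A|}\leq q(A,t)\leq(1-e^{-t})^{|A|}.
\end{equation}
The first bound comes from $\xi^A=\bigcup_{x\in A}\xi^{\{x\}}$, and the second
one from the Harris--FKG inequality. The last one holds because extinction
requires a recovery mark on every site of $A$.

The next Lemma replaces the independence of distinct families.

\begin{lem}
\label{lem:avoid}
Let $A'\subset A$, and let $r\geq0$ be a measurable function of the trajectory
$\xi^{A'}$. Then a.s.:
\[
\P\big(\xi^A_r=\xi^{A'}_r\mid\xi^{A'}\big)\geq q(A,r).
\]
\end{lem}

\begin{proof}
Take a second, independent, graphical representation. Exchange between the two
representations the recovery marks lying in, and the arrows starting from, the
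predictable set $\{(x,s);\,x\in\xi^{A'}_{s-}\}$. This gives two new point
measures with the same deterministic compensators and no common atom. They are
thus again independent graphical representations.

One of them carries the original marks inside this set, and it determines
$\xi^{A'}$. Let $\tilde\xi^A$ be built from the other one, so that
$\tilde\xi^A$ is independent of $\xi^{A'}$. A path from $A$ to a site of
$\xi^A_r\setminus\xi^{A'}_r$ never meets $\xi^{A'}$, so it is also a path for
$\tilde\xi^A$. Therefore $\tilde\xi^A_r=\emptyset$ implies
$\xi^A_r=\xi^{A'}_r$.
\end{proof}

From now on we work under the following assumption.

\medskip
\noindent
$(H1)$ \textbf{The process dies out: $\lim_{t\to\infty}\theta(t)=0$.}
\medskip

The Green function is $G(A,B)=\int_0^\infty P_t(A,B)\,dt$. Notice that
$G(A,\oo)=1$. On the event $\{\xi_K=\{x\}\}$, we denote by $\mathcal R_K\xi$
the path $(\xi_{(K-s)-}-x,\,0\leq s\leq K)$, with $\xi_{0-}=\xi_0$.

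\begin{lem}
\label{lem:last}
For $0<K\leq T\leq\infty$ and $\Psi\geq0$ measurable, we have:
\[
\E_A\big[\Psi(\rev_{[0,K]});\,K<\tau\leq T\big]
=\sum_{C\in S}\Big(\int_0^{T-K}\!\!P_u(A,C)\,du\Big)\,
\E_C\big[\Psi(\mathcal R_K\xi);\,|\xi_K|=1\big].
\]
In particular:
\begin{equation}
\label{eq:marginal}
\P_A\big([\rev_K]=C\big)=G(A,C)\,f_C(K).
\end{equation}
\end{lem}

\begin{proof}
The jump to $\emptyset$ has intensity $\ind_{\{|\xi_{t-}|=1\}}\,dt$. By the
compensation formula, the left-hand side is equal to
$\int_K^T\E_A[\Psi(\mathcal R_K\xi_{t-K+\cdot});\,|\xi_t|=1]\,dt$. Then use the
Markov property at time $u=t-K$.
\end{proof}

\section{Loss of memory before extinction}
\label{sec:memory}

We first extract from the process a last surviving family whose law does not
depend on the initial set (Section \ref{sec:family}). We then use it to
compare the hitting distributions of small sets (Section \ref{sec:hit}).

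\subsection{A last surviving family}
\label{sec:family}

For $s<\tau$, let $x_s$ be the smallest site of $\xi_s$ in the lexicographic
order. The \emph{family} started at time $s$ is:
\[
\zeta^s=\big(\xi^{\{x_s\},s}_t-x_s,\ t\geq0\big).
\]
Conditionally on $\F_s$, on $\{s<\tau\}$, it has law $\P_0$. We have
$x_s+\zeta^s_t\subset\xi_{s+t}$. If equality holds at some time, it holds at
all later times.

The following Lemma says that long families are not over-represented shortly
before extinction.

\begin{lem}
\label{lem:fkg}
For all $a,b>0$ and all $A$, we have:
\[
\int_0^\infty\P_A\big(s<\tau\leq s+b,\ \tau(\zeta^s)>a\big)\,ds\leq b\,\theta(a).
\]
\end{lem}

\begin{proof}
Condition on $\F_s$, with $s<\tau$. For the graphical representation after
time $s$, the event $\{\tau(\zeta^s)>a\}$ is increasing and $\{\tau\leq s+b\}$
is decreasing. By the Harris--FKG inequality, the integrand is at most
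$\theta(a)\,\P_A(s<\tau\leq s+b)$. To conclude, notice that
$\int_0^\infty\ind_{\{s<\tau\leq s+b\}}\,ds=\tau\wedge b$.
\end{proof}

Fix $T>0$, and set $\ell_s=\tau(\zeta^s)\wedge T$.

\begin{prop}
\label{prop:minor}
Assume $(H1)$, and let $A$ be such that $\theta_A(T)\geq3/4$. On an extension
of the probability space, there are an event $\mathcal E$ and a random time
$s_*$, with $s_*<\tau$ on $\mathcal E$, such that:
\begin{itemize}
\item[(i)] On $\mathcal E$, we have $\xi_{s_*+t}=x_{s_*}+\zeta^{s_*}_t$ for all
$t\geq\ell_{s_*}/2$.
\item[(ii)] For every measurable function $g\geq0$, we have:
\[
\E_A\big[g(\zeta^{s_*});\,\mathcal E\big]\geq
\frac1{168}\;\frac{\E_0[(\tau\wedge T)\,g(\xi)]}{\Theta(T)}\cdot
\]
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: successful atoms and free times.} For $s<\tau$, set:
\[
E_s=\big\{\xi_{s+\ell_s/2}=x_s+\zeta^s_{\ell_s/2}\big\}
\quad\text{and}\quad p_s=\P_A(E_s\mid\F_s,\zeta^s).
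\]
The time $s+\ell_s$ is a stopping time, and $E_s\in\F_{s+\ell_s}$. By the
strong Markov property at this time, $p_s$ is a fixed measurable function of
$\xi_s$ and of $\zeta^s$ restricted to $[0,\ell_s]$. Lemma \ref{lem:avoid}
gives $p_s\geq q(\xi_s,\ell_s/2)>0$.

Set $\kappa=1/(42\,\Theta(T))$. Let $\mathcal N$ be a Poisson point measure on
$\R_+\times[0,1]$ with intensity $\kappa\,ds\,du$, independent of the graphical
representation. We only consider its atoms $(s,u)$ with $s<\tau$. Such an atom
is \emph{successful} if $E_s$ holds and $u\leq q(\xi_s,\ell_s/2)/p_s$. This is
decided at time $s+\ell_s$. The threshold is chosen so that:
\begin{equation}
\label{eq:success}
\int_0^1\P_A\big((s,u)\text{ is successful}\mid\F_s,\zeta^s\big)\,du
=q(\xi_s,\ell_s/2).
\end{equation}

A time $s<\tau$ is \emph{free} if every atom $(s',u')$ with $s'<s$ satisfies
$s'+\ell_{s'}\leq s$ and is not successful. This event depends only on $\F_s$
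and on the atoms before $s$. At most one successful atom lies at a free time,
since no time is free after a successful atom. Let $\mathcal E$ be the event
that there is one, and let $s_*$ be its time. Then (i) holds.

\medskip
\emph{Step 2: the law of the selected family.} For $r>0$, let
$I_r=[\tau-r,\tau)\cap\R_+$ and:
\[
m(r)=\E_A\big[\Leb\{s\in I_r;\ s\text{ is free}\}\big].
\]
The Markov property at time $s$ gives:
\begin{equation}
\label{eq:m}
\int_0^\infty\E_A\big[q(\xi_s,r);\,s<\tau,\ s\text{ free}\big]\,ds
=\int_0^\infty\P_A(s<\tau\leq s+r,\ s\text{ free})\,ds=m(r).
\end{equation}
We get:
\begin{align}
\E_A\big[g(\zeta^{s_*});\,\mathcal E\big]
&=\kappa\int_0^\infty\E_A\big[g(\zeta^s)\,q(\xi_s,\ell_s/2);\,
s<\tau,\ s\text{ free}\big]\,ds\notag\\
&=\kappa\,\E_0\Big[g(\xi)\,m\Big(\frac{\tau\wedge T}2\Big)\Big],
\label{eq:law}
\end{align}
where the first equality follows from Mecke's formula and \eqref{eq:success}.
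The second one follows from \eqref{eq:m}, because $\zeta^s$ has law $\P_0$ and
is independent of the past at time $s$.

The same computation, with $g=1$ and without the requirement that $s$ be free,
replaces $m(r)$ by $\E_A[\tau\wedge r]\leq r$. Hence:
\begin{equation}
\label{eq:exists}
\P_A(\text{there is a successful atom})\leq\kappa\,\Theta(T)/2 .
\end{equation}

\medskip
\emph{Step 3: a lower bound on $m$.} Let $0<r\leq T/2$. If a time of $I_r$ is
not free, then either there is a successful atom, or this time lies in
$[s,s+\ell_s)$ for some atom $(s,u)$.

Suppose that $\tau-s\in(2^ir,2^{i+1}r]$ with $i\geq1$, and that
$[s,s+\ell_s)$ meets $I_r$. Then $\ell_s>(2^i-1)r\geq a_i$, where
$a_i=2^{i-1}r$. Therefore, for all $s<\tau$:
\[
\Leb\big(I_r\cap[s,s+\ell_s)\big)\leq\ell_s\,\ind_{\{\tau-s\leq2r\}}
+r\sum_{i\geq1,\ a_i<T}\ind_{\{\tau-s\leq4a_i,\ \tau(\zeta^s)>a_i\}} .
\]
Write $\ell_s=\int_0^T\ind_{\{\tau(\zeta^s)>a\}}\,da$ and apply Lemma
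\ref{lem:fkg} to each term. We obtain:
\begin{align*}
\int_0^\infty\E_A\big[\Leb\big(I_r\cap[s,s+\ell_s)\big);\,s<\tau\big]\,ds
&\leq2r\,\Theta(T)+r\sum_{i\geq1,\ a_i<T}4a_i\,\theta(a_i)\\
&\leq10\,r\,\Theta(T),
\end{align*}
where we used $a_i\theta(a_i)\leq2\int_{a_i/2}^{a_i}\theta$ for the last
inequality. Together with Mecke's formula and \eqref{eq:exists}, this gives:
\[
m(r)\geq\E_A[\tau\wedge r]-\Big(10+\frac12\Big)\kappa\,\Theta(T)\,r
\geq\frac{3r}4-\frac r4=\frac r2\cdot
\]
Insert this bound in \eqref{eq:law} to get (ii).
\end{proof}

\subsection{Hitting distributions from infinity}
\label{sec:hit}

Criticality enters through the next assumption.

\medskip
\noindent
$(H2)$ \textbf{The mean extinction time is infinite:
$\lim_{T\to\infty}\Theta(T)=\infty$.}
\medskip

For $J\geq1$, let $\sigma_J=\inf\{t\geq0;\,|\xi_t|\leq J\}$. The size of $\xi$
changes by steps of one, so $|\xi_{\sigma_J}|=J$ under $\P_A$ if $|A|\geq J$.
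We denote by $H_J(A,\cdot)$ the law of $[\xi_{\sigma_J}]$ under $\P_A$.

\begin{lem}
\label{lem:doeblin}
Assume $(H1)$--$(H2)$. For every $J\geq1$ there is $J'\geq J$ such that
$\|H_J(A,\cdot)-H_J(A',\cdot)\|\leq1-10^{-3}$ whenever $|A|,|A'|\geq J'$.
\end{lem}

\begin{proof}
By $(H1)$, choose $K$ with $J\theta(K/2)\leq1/2000$. By $(H2)$, choose $T$ with
$\Theta(T)\geq2K$. By \eqref{eq:basic}, choose $J'\geq J$ such that
$\theta_A(T)\geq3/4$ whenever $|A|\geq J'$.

For a trajectory $\zeta$, let $\Phi(\zeta)$ be the class of $\zeta_t$ at the
first time $t\geq(\tau(\zeta)\wedge T)/2$ such that $|\zeta_t|\leq J$. Define a
finite measure on $S$ by:
\[
\nu(E)=\frac{\E_0[\tau\wedge T;\ \tau>K,\ \Phi(\xi)\in E]}{168\,\Theta(T)}\cdot
\]
Its total mass is at least $(\Theta(T)-K)/(168\,\Theta(T))\geq1/336$.

Let $|A|\geq J'$, and apply Proposition \ref{prop:minor}. On
$\mathcal E\cap\{\tau(\zeta^{s_*})>K\}$ we have $\tau=s_*+\tau(\zeta^{s_*})$,
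and thus $\tau-(s_*+\ell_{s_*}/2)>K/2$. If moreover $\tau-\sigma_J\leq K/2$,
then $\sigma_J>s_*+\ell_{s_*}/2$, which implies
$[\xi_{\sigma_J}]=\Phi(\zeta^{s_*})$. The strong Markov property and
\eqref{eq:basic} give $\P_A(\tau-\sigma_J>K/2)\leq J\theta(K/2)$. We deduce
that, for all $E\subset S$:
\[
H_J(A,E)\geq\nu(E)-\frac1{2000}\cdot
\]
For $|A|,|A'|\geq J'$, it follows that:
\[
H_J(A,E)-H_J(A',E)=1-H_J(A,E^c)-H_J(A',E)\leq1-\frac1{336}+\frac1{1000}\cdot
\]
The right-hand side is smaller than $1-10^{-3}$.
\end{proof}

\begin{prop}
\label{prop:hit}
Assume $(H1)$--$(H2)$. For every $J_0\geq1$, the probability measure
$H_{J_0}(A,\cdot)$ converges in total variation as $|A|\to\infty$.
\end{prop}

\begin{proof}
For $J\geq J_0$, set:
\[
\osc(J)=\sup_{|A|,|A'|\geq J}\|H_{J_0}(A,\cdot)-H_{J_0}(A',\cdot)\| .
\]
This is a non-increasing function of $J$. For $|A|\geq J$, the strong Markov
property gives $H_{J_0}(A,\cdot)=\sum_{|B|=J}H_J(A,B)H_{J_0}(B,\cdot)$. Lemma
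\ref{lem:doeblin} then implies $\osc(J')\leq(1-10^{-3})\osc(J)$. Hence
$\osc(J)$ tends to $0$, and we conclude by completeness.
\end{proof}

\section{The process seen from the extinction time}
\label{sec:top}

\subsection{Convergence of the reversed process}

We denote by $\omega$ the canonical process on the space of c\`adl\`ag paths
from $\R_+$ to the finite subsets of $\Z^d$.

\begin{theo}
\label{theo:top}
Assume $(H1)$--$(H2)$.
\begin{itemize}
\item[(i)] There is a probability measure $\Q$, carried by paths which never
reach $\emptyset$, such that for every $K>0$:
\[
\lim_{J\to\infty}\ \sup_{|A|\geq J}\
\big\|\P_A(\rev_{[0,K]}\in\cdot)-\Q(\omega_{[0,K]}\in\cdot)\big\|=0 .
\]
\item[(ii)] For every $B\in S$, the limit $\pi(B)=\lim_{|A|\to\infty}G(A,B)$
exists in $(0,\infty)$. The measure $\pi$ is stationary, and $\pi(\oo)=1$.
\item[(iii)] For $K>0$ and $\Psi\geq0$ measurable, we have:
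\begin{equation}
\label{eq:Q}
\Q\big[\Psi(\omega_{[0,K]})\big]=\sum_{C\in S}\pi(C)\,
\E_C\big[\Psi(\mathcal R_K\xi);\,|\xi_K|=1\big].
\end{equation}
Under $\Q$, the process $[\omega]$ is a Markov chain started at $\oo$, with
transition probabilities $\hat P_t(B,C)=\pi(C)P_t(C,B)/\pi(B)$.
\end{itemize}
\end{theo}

\begin{proof}
On $\{\tau-\sigma_J>K\}$, the path $\rev_{[0,K]}$ is a translation invariant
function of the trajectory after time $\sigma_J$. By \eqref{eq:basic}, for
$|A|\geq J$, the law of $\rev_{[0,K]}$ under $\P_A$ is therefore within
distance $(1-e^{-K})^J$ of:
\[
\sum_{B\in S}H_J(A,B)\,\P_B(\rev_{[0,K]}\in\cdot).
\]
This mixture converges as $|A|\to\infty$, by Proposition \ref{prop:hit}. As $J$
is arbitrary, the laws of $\rev_{[0,K]}$ satisfy the Cauchy criterion. Their
limits are consistent as $K$ varies. They do not charge paths reaching
$\emptyset$, since $q(A,K)$ tends to $0$. This proves (i).

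From (i) and \eqref{eq:marginal}, $G(A,C)$ converges to a finite limit $\pi(C)$,
and for all $K>0$:
\begin{equation}
\label{eq:Qmarg}
\Q([\omega_K]=C)=\pi(C)\,f_C(K).
\end{equation}
We have $\pi(\oo)=1$ because $G(A,\oo)=1$. Now apply Lemma \ref{lem:last}, with
$T=\infty$, to a bounded function $\Psi$ which vanishes outside
$\{[\omega_K]=C\}$. Letting $|A|\to\infty$ and then summing over $C$, we get
\eqref{eq:Q}.

In particular, for $0=s_0<s_1<\dots<s_n$ and $B_0=\oo$:
\[
\Q\big([\omega_{s_i}]=B_i,\ 1\leq i\leq n\big)
=\pi(B_n)\prod_{i=1}^nP_{s_i-s_{i-1}}(B_i,B_{i-1}).
\]
Take $n=2$, sum over $B_2$ and compare with \eqref{eq:Qmarg}. This gives
$\pi P_t=\pi$. Then $\pi(B)\geq P_1(\oo,B)>0$, and the last display is the law
of the Markov chain with transitions $\hat P_t$.
\end{proof}

\subsection{Uniqueness of the stationary measure}

\begin{theo}
\label{theo:unique}
Assume $(H1)$--$(H2)$. Every stationary measure is a multiple of $\pi$.
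\end{theo}

\begin{proof}
Let $\mu$ be a non-zero stationary measure. By irreducibility $\mu(\oo)>0$, and
we may assume that $\mu(\oo)=1$. Consider the $\sigma$-finite measure
$\P_\mu=\sum_C\mu(C)\P_C$. Fix $B\in S$, and set $E=\{[\rev_1]=B\}$.
Stationarity and Lemma \ref{lem:last} give, for $T\geq1$:
\begin{equation}
\label{eq:flux}
\P_\mu(\tau\leq T)=T\quad\text{and}\quad
\P_\mu(E,\,\tau\leq T)=(T-1)\,\mu(B)f_B(1).
\end{equation}
The first equality and \eqref{eq:basic} imply that, for every $J$:
\[
\mu_J:=\mu(\{C;\,|C|<J\})\leq(1-\theta(1))^{-J}<\infty .
\]

Let $0<2\varepsilon<\pi(B)f_B(1)$. By Theorem \ref{theo:top} and
\eqref{eq:Qmarg}, choose $J$ such that $\P_C(E)\geq\pi(B)f_B(1)-\varepsilon$
whenever $|C|=J$. Then choose $K$ such that $J\theta(K)\leq\varepsilon$. We
have:
\begin{align*}
(T+K)\,\mu(B)f_B(1)
&\geq\P_\mu(E,\,\tau\leq T+K)\\
&\geq\big(\pi(B)f_B(1)-2\varepsilon\big)\,
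\P_\mu(|\xi_0|\geq J,\ \sigma_J\leq T)\\
&\geq\big(\pi(B)f_B(1)-2\varepsilon\big)\,(T-\mu_J).
\end{align*}
The first and third inequalities follow from \eqref{eq:flux} and
$\sigma_J\leq\tau$. The second one follows from the strong Markov property at
time $\sigma_J$. Letting $T\to\infty$ and then $\varepsilon\to0$, we get
$\mu(B)\geq\pi(B)$ for all $B$. Since
$\sum_B\mu(B)f_B(1)=1=\sum_B\pi(B)f_B(1)$ by stationarity, we conclude that
$\mu=\pi$.
\end{proof}

\begin{rem}
Theorem \ref{theo:top} (i) is false in the subcritical phase. There, the Yaglom
limit of \cite{SS14} implies that $\theta(t+1)/\theta(t)$ has a limit smaller
than $1$. Choose $t_n$ with $n\theta(t_n)=1$. Start from $n$ sites so far apart
that, with probability tending to $1$, their families stay at mutual distance
at least $n$. With probability bounded away from $0$, exactly two families are
alive at time $t_n$ and none at time $t_n+1$. Then $\rev_1$ has diameter at
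least $n$, so its law is not tight.
\end{rem}

\section{Some applications}
\label{sec:appli}

\subsection{Conditioning on a late extinction}

We need to know that a process which has survived for a long time is large.
For this we use the classical restart construction, see Durrett \cite{Du84}.

Set $s_1=0$ and, as long as $s_k<\tau$, set $s_{k+1}=s_k+\tau(\zeta^{s_k})$.
Each $s_{k+1}$ is a stopping time at which a site of $\xi$ recovers. Hence the
construction stops after finitely many steps, and the intervals
$[s_k,s_{k+1})$ form a partition of $[0,\tau)$. Define:
\[
\rho_A=\sum_{k\geq1}\P_A(s_k\in\cdot\,,\ s_k<\tau)
\quad\text{and}\quad h(A)=\rho_A(\R_+),
\]
where the sum runs over the indices for which $s_k$ is defined. We set
$h(\emptyset)=0$.

\begin{lem}
\label{lem:restart}
Assume $(H1)$--$(H2)$.
\begin{itemize}
\item[(i)] We have $1\leq h(A)\leq|A|$ and $\E_A[h(\xi_t)]=h(A)$ for all
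$t\geq0$.
\item[(ii)] Let $a_n$ be non-negative functions on $S$, extended by
$a_n(\emptyset)=0$. If $\liminf_na_n\geq h$ pointwise and
$\limsup_n\E_0[a_n(\xi_1)]\leq1$, then $a_n\to h$ pointwise and
$\E_0[a_n(\xi_1)]\to1$.
\item[(iii)] As $t\to\infty$, we have $\theta_A(t)/\theta(t)\to h(A)$ and
$\theta(t+1)/\theta(t)\to1$.
\end{itemize}
\end{lem}

\begin{proof}
Decompose $\{\tau>t\}$ according to the interval $[s_k,s_{k+1})$ which contains
$t$. The strong Markov property gives:
\begin{equation}
\label{eq:conv}
\theta_A(t)=\int_{[0,t]}\theta(t-s)\,\rho_A(ds)\geq\theta(t)\,\rho_A([0,t]).
\end{equation}
With \eqref{eq:basic}, this implies $h(A)\leq|A|$. The term $k=1$ gives
$h(A)\geq1$.

Let $\hat\theta_A(z)=\int_0^\infty e^{-zt}\theta_A(t)\,dt$. By \eqref{eq:conv},
the ratio $\hat\theta_A(z)/\hat\theta(z)$ is the Laplace transform of $\rho_A$.
It thus increases to $h(A)$ as $z\downarrow0$. The Markov property gives:
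\[
\hat\theta_A(z)=\int_0^te^{-zs}\theta_A(s)\,ds
+e^{-zt}\,\E_A\big[\hat\theta_{\xi_t}(z)\big].
\]
Divide by $\hat\theta(z)$, which tends to infinity by $(H2)$, and let
$z\downarrow0$. This proves (i).

Point (ii) follows from Fatou's lemma, since $\E_0[h(\xi_1)]=1$ and
$P_1(\oo,B)>0$ for all $B$. For (iii), let $t_n\to\infty$ and apply (ii) to
$a_n(A)=\theta_A(t_n)/\theta(t_n)$. The first hypothesis holds by
\eqref{eq:conv}. The second one holds because
$\E_0[a_n(\xi_1)]=\theta(t_n+1)/\theta(t_n)\leq1$.
\end{proof}

\begin{cor}
\label{cor:late}
Assume $(H1)$--$(H2)$, and fix $A$. For every $K>0$, the law of $\rev_{[0,K]}$
under $\P_A(\,\cdot\mid\tau>t)$ converges in total variation, as $t\to\infty$,
to the law of $\omega_{[0,K]}$ under $\Q$. Moreover, for $B\in S$:
\begin{equation}
\label{eq:integrated}
\lim_{t\to\infty}\frac1{\theta(t)}\int_t^\infty P_s(A,B)\,ds=h(A)\,\pi(B).
\end{equation}
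\end{cor}

\begin{proof}
By \eqref{eq:basic} and Lemma \ref{lem:restart} (iii), we have for every $J$:
\[
\P_A(1\leq|\xi_t|\leq J)\leq(1-\theta(1))^{-J}
\big(\theta_A(t)-\theta_A(t+1)\big)=o(\theta_A(t)).
\]
So $|\xi_t|$ tends to infinity in probability under
$\P_A(\,\cdot\mid\tau>t)$. The first claim follows from the Markov property at
time $t$, \eqref{eq:basic} and Theorem \ref{theo:top} (i).

The integral in \eqref{eq:integrated} is equal to $\E_A[G(\xi_t,B);\,\tau>t]$,
and $G(\cdot,B)$ is bounded by $1/f_B(1)$ according to \eqref{eq:marginal}. We
conclude with Theorem \ref{theo:top} (ii) and Lemma \ref{lem:restart} (iii).
\end{proof}

\subsection{A local limit theorem}

We now differentiate \eqref{eq:integrated}. No monotonicity of $P_t(A,B)$ in
$t$ is available, and we shall prove an approximate one. Set
$\varphi_t(x)=\P_0(x\in\xi_t)$. We need two further assumptions.

\medskip
\noindent
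$(H3)$ \textbf{There are $M<\infty$ and $\alpha>2$ such that, for all $t\geq0$:}
\[
\sum_{x}\varphi_t(x)\leq M\quad\text{and}\quad
\sup_x\varphi_t(x)\leq M(1+t)^{-\alpha}.
\]

\noindent
$(H4)$ \textbf{The limit $c=\lim_{t\to\infty}t\,\theta(t)$ exists in
$(0,\infty)$.}
\medskip

Notice that $(H4)$ implies $(H1)$ and $(H2)$.

For $R\geq1$, there are $R^d$ translates of the partition of $\Z^d$ into the
cubes $Rz+\{0,\dots,R-1\}^d$, $z\in\Z^d$. Let $h_R(A)$ be the average, over
these partitions $\mathcal P$, of $\sum_{Q\in\mathcal P}h(A\cap Q)$. The next
Lemma says that $h$ is almost additive over large cubes. It is proved in
Section \ref{sec:proof}.

\begin{lem}
\label{lem:cubes}
Assume $(H3)$--$(H4)$. Then
$\limsup_{R\to\infty}\ \sup_{u\geq0}\E_0[h_R(\xi_u)]\leq1$.
\end{lem}

\begin{theo}
\label{theo:llt}
Assume $(H3)$--$(H4)$. For all $A,B\in S$, we have:
\[
\lim_{t\to\infty}t^2P_t(A,B)=c\,h(A)\,\pi(B).
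\]
In particular, $t^2f_A(t)$ converges to $c\,h(A)$.
\end{theo}

\begin{proof}
Fix $B$. Let $g(C)=1$ if $C$ is non-empty and contained in a translate of $B$,
and $g(C)=0$ otherwise. Set:
\[
F_A(t)=\E_A[g(\xi_t)],\qquad F=F_{\{0\}},\qquad
\gamma=c\sum_{C\in S}\pi(C)\,g(C)\in(0,\infty).
\]
On $S$, the function $g$ is the indicator of $B$ plus the indicators of
finitely many classes of smaller cardinality. By induction on $|B|$, it is
enough to prove that $t^2F_A(t)\to\gamma\,h(A)$. From \eqref{eq:integrated} and
$(H4)$, we know that:
\begin{equation}
\label{eq:tail}
\lim_{t\to\infty}t\int_t^\infty F(s)\,ds=\gamma .
\end{equation}

\medskip
\emph{Step 1: the order of magnitude.} As $g(C\cup C')\leq g(C)+g(C')$, we
have:
\begin{equation}
\label{eq:subadd}
F_{A\cup A'}\leq F_A+F_{A'} .
\end{equation}
Hence $F(t+u)=\E_0[F_{\xi_u}(t)]\leq MF(t)$ for all $t,u\geq0$. This gives:
\[
\frac1{Mt}\int_t^{2t}F\leq F(t)\leq\frac{2M}t\int_{t/2}^tF .
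\]
By \eqref{eq:tail}, the quantity $\gamma_-=\liminf_{t\to\infty}t^2F(t)$ lies in
$(0,\infty)$.

\medskip
\emph{Step 2: a lower bound for other initial sets.} Fix $u>0$, and let $t>u$.
Consider the event that $s_k\leq u$, $s_k<\tau$, $g(\zeta^{s_k}_{t-s_k})=1$ and
$\xi_t=x_{s_k}+\zeta^{s_k}_{t-s_k}$. It implies $t\in[s_k,s_{k+1})$, so these
events are disjoint as $k$ varies. It also implies $g(\xi_t)=1$. The strong
Markov property and Lemma \ref{lem:avoid} give:
\[
F_A(t)\geq\sum_{k\geq1}\E_A\big[F(t-s_k)\,q(\xi_{s_k},t-s_k);\
s_k\leq u,\ s_k<\tau\big].
\]
Use Fatou's lemma and $(H1)$, and then let $u\to\infty$, to get:
\begin{equation}
\label{eq:lower}
\liminf_{t\to\infty}t^2F_A(t)\geq\gamma_-\,h(A).
\end{equation}

\medskip
\emph{Step 3: approximate monotonicity.} We say that a sequence $t_n\to\infty$
is \emph{minimizing} if $t_n^2F(t_n)\to\gamma_-$. For such a sequence, set
$a_n(A)=t_n^2F_A(t_n-1)/\gamma_-$. We have
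$\E_0[a_n(\xi_1)]=t_n^2F(t_n)/\gamma_-\to1$. By \eqref{eq:lower} and Lemma
\ref{lem:restart} (ii), it follows that:
\begin{equation}
\label{eq:an}
\lim_{n\to\infty}a_n(A)=h(A)\quad\text{for all }A\in S .
\end{equation}

Fix $R$. The subsets of a cube of side $R$ form finitely many classes, so
$a_n\leq(1+\delta_n)h$ on these subsets, with $\delta_n\to0$. By
\eqref{eq:subadd}, we get $a_n\leq(1+\delta_n)h_R$ on $S$. Therefore, for all
$u\geq0$:
\[
t_n^2F(t_n-1+u)=\gamma_-\,\E_0[a_n(\xi_u)]
\leq\gamma_-(1+\delta_n)\,\E_0[h_R(\xi_u)].
\]
Let $n\to\infty$ and then $R\to\infty$. Lemma \ref{lem:cubes} gives, for every
minimizing sequence:
\begin{equation}
\label{eq:mono}
\limsup_{n\to\infty}\ t_n^2\sup_{t\geq t_n}F(t)\leq\gamma_- .
\end{equation}

\medskip
\emph{Step 4: conclusion.} Let $\delta\in(0,1)$. Take a minimizing sequence and
integrate $F$ over $[t_n,(1+\delta)t_n]$. From \eqref{eq:tail} and
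\eqref{eq:mono}, we get $\gamma\delta/(1+\delta)\leq\delta\gamma_-$. As $\delta$
is arbitrary, $\gamma_-\geq\gamma$.

Now let $u_n\to\infty$ be any sequence. By \eqref{eq:tail}, the integral of $F$
over $[(1-\delta)u_n,u_n]$ is equivalent to that of $\gamma t^{-2}$. So this
interval contains a point $t_n$ with $t_n^2F(t_n)\leq\gamma+o(1)$. It follows
that $\gamma_-=\gamma$ and that $(t_n)$ is minimizing. Then \eqref{eq:mono}
gives $\limsup_nu_n^2F(u_n)\leq\gamma(1-\delta)^{-2}$.

We have proved that $t^2F(t)\to\gamma$. Every sequence tending to infinity is
thus minimizing, and \eqref{eq:an} gives $t^2F_A(t)\to\gamma\,h(A)$.
\end{proof}

\subsection{Conditioning on the extinction time}

Let $\P^{(t)}_A$ be the law of the process conditioned on $\{|\xi_t|=1\}$ and
sent to $\emptyset$ at time $t$. By the compensation formula, this is a regular
version of $\P_A(\,\cdot\mid\tau=t)$. According to Lemma \ref{lem:restart} (i),
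we may define a probability measure $\P^h_A$ by its density $h(\xi_K)/h(A)$ with
respect to $\P_A$ on $\sigma(\xi_s,s\leq K)$, for all $K\geq0$.

\begin{cor}
\label{cor:exact}
Assume $(H3)$--$(H4)$, and fix $A$ and $K>0$. The law of
$(\xi_{[0,K]},\rev_{[0,K]})$ under $\P^{(t)}_A$ converges in total variation,
as $t\to\infty$, to the law of $(\xi_{[0,K]},\omega_{[0,K]})$ under
$\P^h_A\otimes\Q$.
\end{cor}

\begin{proof}
Let $t>2K$. Use the Markov property at times $K$ and $t-K$, together with
\eqref{eq:Q}. The law under consideration has the following density with
respect to $\P_A\otimes\Q$:
\[
\ind_{\{\xi_K\neq\emptyset\}}\,
\frac{P_{t-2K}([\xi_K],[\omega_K])}{f_A(t)\,\pi([\omega_K])}\cdot
\]
By Theorem \ref{theo:llt}, this density converges pointwise to
$h(\xi_K)/h(A)$, whose integral is $1$. We conclude with Scheff\'e's lemma.
\end{proof}

\subsection{Proof of Lemma \ref{lem:cubes}}
\label{sec:proof}

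For $w\neq0$, let $\beta_w(t)$ be the probability that both $\xi^{\{0\}}_t$ and
$\xi^{\{w\}}_t$ are non-empty. It is equal to $2\theta(t)-\theta_{\{0,w\}}(t)$.
By Lemma \ref{lem:restart} (iii), the limit
$k(w)=\lim_{t\to\infty}\beta_w(t)/\theta(t)$ exists.

Let $\mathcal P$ be a partition into cubes. Bonferroni's inequality gives:
\[
\sum_{Q\in\mathcal P}\theta_{A\cap Q}(t)\leq\theta_A(t)+\sum\beta_{y-x}(t),
\]
where the last sum runs over the pairs of sites $x,y\in A$ lying in different
cubes. The proportion of the $R^d$ partitions which separate $x$ and $x+w$ is
at most $1\wedge(\|w\|_1/R)$. Divide by $\theta(t)$, let $t\to\infty$ and average
over $\mathcal P$. Then take $A=\xi_u$ and use $\E_0[h(\xi_u)]=1$ to get:
\[
\sup_{u\geq0}\E_0[h_R(\xi_u)]\leq1+\sum_{w\neq0}k(w)\,n(w)
\Big(1\wedge\frac{\|w\|_1}R\Big),
\]
where $n(w)=\sup_{u\geq0}\sum_x\P_0(\{x,x+w\}\subset\xi_u)$. By dominated
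convergence, it is enough to prove that $\sum_{w\neq0}k(w)n(w)<\infty$.

We use the usual tree-graph bounds. Set $b_s=\varphi_s*D*\varphi_s$. This
function is symmetric, and $(H3)$ gives:
\begin{equation}
\label{eq:b}
\sum_wb_s(w)\leq M^2\quad\text{and}\quad\sup_wb_s(w)\leq M^2(1+s)^{-\alpha}.
\end{equation}

Consider two paths from the origin which end at distinct sites $x$ and $y$ at
time $u$. They separate for the last time at some time $s$, when one of them
follows an arrow from $z$ to $z'$ while the other stays at $z$. Afterwards they
are disjoint. Mecke's formula and the BK inequality bound
$\P_0(\{x,y\}\subset\xi_u)$ by:
\[
\lambda\int_0^uds\sum_{z,z'}\varphi_s(z)\,D(z'-z)\,
\varphi_{u-s}(x-z)\,\varphi_{u-s}(y-z')
\]
plus the same term with $x$ and $y$ exchanged. Take $y=x+w$ and sum over $x$ to
get:
\[
n(w)\leq2\lambda M\int_0^\infty b_s(w)\,ds .
\]

Next, consider two paths from $0$ and $w$ which both reach time $t$. Either they
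are disjoint, or they first meet at some time $s$, when one of them follows an
arrow. The same two tools give:
\[
\beta_w(t)\leq\theta(t)^2+2\lambda\int_0^tb_s(w)\,\theta(t-s)\,ds .
\]
By $(H4)$, the ratio $\theta(t-s)/\theta(t)$ is bounded for $s\leq t/2$, and it
tends to $1$ for fixed $s$. By \eqref{eq:b}, the integral over $[t/2,t]$ is
$O(t^{1-\alpha})=o(\theta(t))$. Hence:
\[
k(w)\leq2\lambda\int_0^\infty b_s(w)\,ds .
\]

Finally, \eqref{eq:b} gives
$\sum_wb_s(w)b_{s'}(w)\leq M^4(1+s\vee s')^{-\alpha}$. This is integrable on
$\R_+^2$ since $\alpha>2$, which ends the proof.\qed

\section{Two examples}
\label{sec:ex}

We now take $\lambda=\lambda_c$, the threshold above which the process started
from one site survives with positive probability.

\subsection{The nearest-neighbour process}

Here $d\geq1$, and $D$ is uniform on the $2d$ neighbours of the origin.

\begin{lem}
\label{lem:nn}
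Assumptions $(H1)$ and $(H2)$ hold.
\end{lem}

\begin{proof}
Assumption $(H1)$ is the main theorem of \cite{BG90}. For $(H2)$, we use the
mean-field bound of \cite{BG91}, see also Aizenman and Jung \cite{AJ07}: for
$\lambda$ in a right neighbourhood of $\lambda_c$, the survival probability is
at least a positive constant times $\lambda-\lambda_c$.

Split the recovery marks of the critical process into two independent families,
with rates $1-\varepsilon$ and $\varepsilon$. With the first family only, we get
a time change of the contact process with parameter
$\lambda_c/(1-\varepsilon)$. For small $\varepsilon$, it survives with
probability at least $c_0\varepsilon$, for some constant $c_0>0$. A given path
of duration $t$ avoids the second family with probability $e^{-\varepsilon t}$.
Hence $\theta(t)\geq c_0\,\varepsilon\,e^{-\varepsilon t}$. The choice
$\varepsilon=1/t$ gives $\theta(t)\geq c_0/(et)$ for large $t$, which implies
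$(H2)$.
\end{proof}

Theorems \ref{theo:top} and \ref{theo:unique} and Corollary \ref{cor:late}
therefore hold in every dimension.

\subsection{The spread-out process}

Here $d>4$, and $D$ is uniform on $\{x\in\Z^d;\,0<\|x\|_\infty\leq L\}$.

\begin{lem}
\label{lem:spread}
There is $L_0(d)$ such that $(H3)$ and $(H4)$ hold for all $L\geq L_0(d)$.
\end{lem}

\begin{proof}
Theorem 1.1 of van der Hofstad and Sakai \cite{HS04} states that, for $L$ large,
$\sum_x\varphi_t(x)$ converges to a finite limit and
$\sup_x\varphi_t(x)\leq e^{-t}+CL^{-d}(1+t)^{-d/2}$. This gives $(H3)$ with
$\alpha=d/2$. For $L$ large, van der Hofstad and Holmes \cite{HH13} prove that
$t\,\theta(t)$ converges to a positive and finite constant, which is $(H4)$.
\end{proof}

All the results of Sections \ref{sec:top} and \ref{sec:appli} thus apply to this
process, including Theorem \ref{theo:llt} and Corollary \ref{cor:exact}.

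\end{document}
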